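\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{mathpazo}
\usepackage{hyperref}
\usepackage{mathrsfs}
\usepackage{amssymb, amsmath}
\usepackage{enumitem}

\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\se}{\subseteq}
\newcommand{\lra}{\longrightarrow}
\newcommand{\inv}{^{-1}}
\newcommand{\Hb}{\mathrm{H}_{\mathrm b}}
\newcommand{\la}{\ell^\infty_{\mathrm{alt}}}
\newcommand{\Symf}{\mathrm{Sym}_{\mathrm f}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\bcd}{bcd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
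\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Simple groups with prescribed bounded cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The dimensions of the real bounded cohomology of a group can be prescribed freely in all degrees $n\geq 2$. In particular, every integer $n\geq 2$ occurs as a bounded-cohomological dimension. The groups that we construct act on dense trees modelled on the Wa\.zewski dendrites; they can be chosen finitely generated and simple.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\renewcommand{\thesubsection}{{\thesection.\Alph{subsection}}}

\section{Introduction}
This article is concerned with the size of the bounded cohomology $\Hb^n(G)$ of a discrete group $G$, taken with trivial real coefficients. This space is a line in degree zero and it vanishes in degree one. We ask which sequences of dimensions can occur in the remaining degrees.

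Two kinds of behaviour are familiar. Many groups are \emph{boundedly acyclic}, which means that $\Hb^n(G)=0$ for all $n>0$. This holds for amenable groups~\cite{Johnson}, for the compactly supported homeomorphisms of $\RR^d$~\cite{MM}, and for Thompson's group $F$~\cite{Monod22}. Other groups have classes of arbitrarily high degree. Thus Monod--Nariman~\cite{MN} proved that the bounded cohomology of $\Homeo_+(S^1)$ is the polynomial ring on the Euler class, and Fournier-Facio--L\"oh--Moraschini~\cite{FLM2} gave finitely generated groups for which $\Hb^n$ is infinite-dimensional for every $n\geq 2$.

\medskip
L\"oh~\cite{Loeh} studied the \emph{bounded-cohomological dimension}
$$\bcd(G)=\sup\{n : \Hb^n(G)\neq 0\}$$
and pointed out that no value other than $0$ and $\infty$ was known to occur. To our knowledge, the following problem has remained open, even for uncountable groups:

\itshape Is there a group whose bounded-cohomological dimension is finite and non-zero\upshape?

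\medskip
It turns out that the different degrees impose no constraint on each other.

\begin{thm}\label{thm:i:main}
Let $(d_n)_{n\geq 2}$ be any sequence with values in $\{0,1,2,\ldots\}\cup\{2^{\aleph_0}\}$. There is a finitely generated simple group $G$ such that $\dim \Hb^n(G)=d_n$ for all $n\geq 2$.
\end{thm}

\begin{cor}\label{cor:i:sphere}
For every $n\geq 2$ there is a finitely generated simple group whose bounded cohomology is one-dimensional in degree $n$ and vanishes in all other positive degrees.

The values taken by $\bcd$ are therefore exactly $0,2,3,4,\ldots,\infty$.
\end{cor}

Our groups come from dendrites. In their study of the homeomorphism groups of the generalised Wa\.zewski dendrites, Duchesne and Monod use two principles: isomorphisms between finite labelled trees extend, and homeomorphisms given on disjoint pieces can be patched together~\cite[6.1, 2.9]{DM}. They obtain simplicity by feeding an infinite patchwork into a commutator identity of Tits~\cite{Tits}.

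We put these principles to cohomological use. The first leaves a single orbit of configurations of a given size along an arc. The second makes the stabilisers of these configurations boundedly acyclic. Whatever survives must then be located at the branch points, and it can be computed. For a set $N$, denote by $Z(N)$ the Banach space of bounded alternating $2$-cocycles $N^3\to\RR$.

\begin{thm}\label{thm:i:local}
Let $N_1,\ldots,N_r$ be countable sets with at least three elements each, where $r\geq 1$, and let $\Gamma_i<\Sym(N_i)$ be countable subgroups. There is a finitely generated simple group $G$ such that
$$\Hb^{n+2}(G)\ \cong\ \bigoplus_{i=1}^r \Hb^n\big(\Gamma_i; Z(N_i)\big)$$
for all $n\geq 0$.
\end{thm}

The trivial group acting on three points already gives a group with $\bcd(G)=2$. Its only class of positive degree, up to scalars, comes from the orientation of tripods. To reach the other degrees, and notably the odd ones, we take for $\Gamma_i$ a wreath product built from a group that has already been constructed. This moves the bounded cohomology of that group up by exactly one degree.

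\medskip
Several further ingredients are borrowed. The colourings by which we prescribe local actions, and their homogeneity, are those of the \emph{kaleidoscopic groups} of Duchesne--Monod--Wesolek~\cite{DMW}. That article also contains the construction of global $2$-cocycles from local ones which is one half of Lemma~\ref{lem:H1}. Aligned cochains were introduced by Bucher--Monod~\cite{BM}, who showed that they form a resolution in the case of a tree. We allow only regular points as vertices, so that the complex is no longer exact, and the defect is what appears in Theorem~\ref{thm:i:local}. Computing bounded cohomology from an action with boundedly acyclic stabilisers is the method of~\cite{MN,FLM1}, and the underlying vanishing result is Monod's theorem on lamplighter groups~\cite{Monod22}.

We work with subgroups of kaleidoscopic groups that have trivial germs, and we make no claim about the bounded cohomology of the full groups. Nor do we know whether Corollary~\ref{cor:i:sphere} holds with finitely presented groups.

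\bigskip
\subsection*{Location of the proofs}
The formula of Theorem~\ref{thm:i:local} is established for a class of \emph{flexible} groups in Theorem~\ref{thm:formula}. Such groups are constructed in Proposition~\ref{prop:flexible} and made finitely generated and simple by Theorem~\ref{thm:fg}. The proof of Theorem~\ref{thm:i:local} is completed at the end of Section~\ref{sec:fg}. The shift of degree is Proposition~\ref{prop:shift}, from which Theorem~\ref{thm:i:main} is deduced in Section~\ref{sec:shift}. Corollary~\ref{cor:i:sphere} is a special case.

\tableofcontents

\section{Preliminaries}
For background on bounded cohomology we refer to~\cite{Frigerio,Monod01}. Our convention for commutators is $[a,b]=aba\inv b\inv$.

\subsection{Bounded cohomology}\label{sec:bc}
A \emph{$G$-module} is a real Banach space on which $G$ acts by linear isometries, and morphisms are bounded equivariant linear maps. The bounded cohomology $\Hb^\bullet(G;E)$ is the cohomology of the complex $\ell^\infty(G^{\bullet+1};E)^G$. We shall use two standard facts.

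First, every short exact sequence of $G$-modules induces a long exact sequence; for discrete groups this follows from the open mapping theorem. Consequently, if $0\to E\to E^0\to E^1\to\cdots$ is exact and $\Hb^q(G;E^n)=0$ for all $q>0$ and all $n$, then $\Hb^\bullet(G;E)$ is the cohomology of the complex $(E^\bullet)^G$.

Secondly, for a subgroup $K<G$, the complex $\ell^\infty(G^{\bullet+1};E)^K$ computes $\Hb^\bullet(K;E)$. Indeed, a $K$-equivariant retraction $G\to K$ provides a homotopy equivalence with the standard complex of $K$, and the norms involved depend only on the degree. This implies \emph{Shapiro's lemma}: if $E$ is the $\ell^\infty$-product of spaces $E_s$ that are permuted transitively by $G$, then $\Hb^\bullet(G;E)\cong\Hb^\bullet(G_s;E_s)$.

The next two lemmas are known, compare~\cite{FLM1,MN,MR}. We include the arguments for the form that we need.

\begin{lem}\label{lem:normal}
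Let $K\lhd G$ and let $E$ be a $G$-module with $\Hb^q(K;E)=0$ for all $q>0$. Then $\Hb^\bullet(G;E)\cong\Hb^\bullet(G/K;E^K)$.
\end{lem}

\begin{proof}
By assumption, the $G/K$-modules $\ell^\infty(G^{n+1};E)^K$ form a resolution of $E^K$. Sorting by the coset of the first variable, we see that each of them is an $\ell^\infty$-product whose factors are permuted simply transitively by $G/K$. They have therefore no cohomology in positive degrees, and their invariants form the standard complex of $G$.
\end{proof}

In particular, the class of boundedly acyclic groups is closed under extensions. Being amenable, locally finite groups belong to it.

\begin{lem}\label{lem:uniform}
Let $G$ act on a set $S$. Suppose that there is a boundedly acyclic group $K$ such that every point stabiliser is isomorphic to a retract of $K$. Then $\Hb^q(G;\ell^\infty(S))=0$ for all $q>0$.
\end{lem}

\begin{proof}
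The complex in question is the $\ell^\infty$-product of the complexes $\ell^\infty(G^{\bullet+1})^{G_s}$, where $s$ ranges over representatives of the orbits. By the open mapping theorem, there is $C$ such that every bounded $q$-cocycle $f$ on $K$ has a primitive of norm at most $C\|f\|$. The same constant works for every retract of $K$. Hence $q$-cocycles have primitives in all factors with a common bound.
\end{proof}

For a non-empty set $N$, the complex of bounded alternating cochains
\begin{equation}\label{eq:full}
0\lra\RR\lra\ell^\infty(N)\lra\la(N^2)\lra\la(N^3)\lra\cdots
\end{equation}
is exact, since a cocycle $f$ has the primitive $f(i_0,\cdot)$ for any $i_0\in N$. The map $f\mapsto f(i_0,\cdot,\cdot)$ identifies $Z(N)$ with $\la((N\setminus\{i_0\})^2)$. Thus $Z(N)$ is isomorphic as a Banach space to some $\ell^\infty(S)$. Its dimension is $1$ when $|N|=3$ and $2^{\aleph_0}$ when $|N|=\aleph_0$.

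\subsection{Commuting conjugates}
The only deep result that we quote is the following.

\begin{thm}[Monod~\cite{Monod22}]\label{thm:lamp}
For every group $H$, the restricted wreath product $H\wr\ZZ$ is boundedly acyclic.\qed
\end{thm}

Let us say that $G$ has \emph{many commuting conjugates} if for every finitely generated $H<G$ and every $r\geq1$ there is $t\in G$ such that $H$ commutes with $t^kHt^{-k}$ for all $1\leq k\leq r$. This property passes to restricted direct sums. The following consequence of Theorem~\ref{thm:lamp} is essentially the criterion of Campagnolo--Fournier-Facio--Lodha--Moraschini~\cite{CFLM}.

\begin{lem}\label{lem:mcc}
A group with many commuting conjugates is boundedly acyclic.
\end{lem}

\begin{proof}
Let $f$ be a bounded inhomogeneous cocycle of positive degree on $G$. Taking limits along a free ultrafilter on $\NN$, we extend it to the corresponding ultrapower $G^*$. Let $H<G$ be finitely generated. The elements $t$ given for $r=1,2,\ldots$ define an element of $G^*$ whose powers conjugate $H$ to pairwise commuting subgroups. Hence the inclusion $H\to G^*$ factors through $H\wr\ZZ$.

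All these wreath products are retracts of the single boundedly acyclic group $(\bigoplus_H H)\wr\ZZ$. It follows that $f|_H$ has a primitive whose norm is bounded independently of $H$. A pointwise accumulation point of these primitives, along the directed set of all $H$, is a bounded primitive of $f$.
\end{proof}

\subsection{Coloured trees}
A \emph{palette} consists of a finite set of \emph{types} together with, for each type $\tau$, a countable set $N_\tau$ of \emph{colours} and a group $\Gamma_\tau<\Sym(N_\tau)$. One type, called \emph{regular}, has two colours and its group is the full symmetric group. The other types are the \emph{branch types}. We require that there be at least one of them and that each have at least three colours.

Consider a non-empty countable set $T$ in which every point $x$ has a type, with colours $N_x$ and group $\Gamma_x$, and is given a map $c_x\colon T\setminus\{x\}\to N_x$. We speak accordingly of \emph{regular points} and \emph{branch points}. A finite non-empty set $F\se T$ is a \emph{subtree} if it is the vertex set of a simplicial tree in which, for each $x\in F$, the components of $F\setminus\{x\}$ are the non-empty fibres of $c_x$ in $F$. We call $T$ a \emph{coloured tree} if every finite subset is contained in a subtree.

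A point $z\neq x,y$ is \emph{between} $x$ and $y$ if $c_z(x)\neq c_z(y)$. The \emph{arc} $[x,y]$ consists of $x$, $y$ and the points between them. Its trace on any subtree containing $x$ and $y$ is the geodesic. Statements about finitely many points can therefore be checked in a finite simplicial tree, and we do so without further comment. For instance, arcs are linearly ordered and any three points have a unique median.

\medskip
The set $B(x,i)=c_x\inv(i)$ is a \emph{branch} at $x$; its \emph{boundary} is $\{x\}$. A branch at a regular point is a \emph{half-tree}, and that point is its \emph{root}. For $x\neq y$ we put
$$T(x,y)=B(x,c_x(y))\cap B(y,c_y(x)),$$
with boundary $\{x,y\}$. Branches and the sets $T(x,y)$ are called \emph{pieces}. Any piece $W$ has the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item If $z\notin W$, then $c_z$ is constant on $W$.
\item If $y\notin W$, there is a boundary point $y^*$ of $W$ with $c_z(y)=c_z(y^*)$ for all $z\in W$.
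\end{enumerate}
The complement of a subtree $F$ is partitioned by the \emph{pieces of $F$}: the sets $T(x,y)$ for the edges $xy$ of $F$, and the branches at points of $F$ that do not meet $F$.

\begin{defn}[cf.~\cite{DMW}]
A coloured tree is \emph{kaleidoscopic} if it satisfies the following.
\begin{enumerate}[label=(K\arabic*)]
\item Every map $c_x$ is onto.
\item For all points $x\neq y$, every type $\tau$ and all colours $i\neq j$ in $N_\tau$, there is a point $z$ of type $\tau$ with $c_z(x)=i$ and $c_z(y)=j$.
\end{enumerate}
\end{defn}

Such trees exist. Indeed, each requirement can be met in a finite tree by adding a leaf or subdividing an edge, and countably many steps take care of all of them. One should picture the branch points of a generalised Wa\.zewski dendrite together with a countable arcwise dense set of regular points, although we shall not need the topology.

\subsection{Homogeneity and patchwork}
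Let $T$ be kaleidoscopic. An \emph{automorphism} is a type-preserving bijection $g$ of $T$ such that for every $x$ there is $g_x\in\Gamma_x$ with
$$c_{gx}(gy)=g_x\,c_x(y)\qquad\text{for all } y\neq x.$$
The element $g_x$ is unique and is called the \emph{local action} at $x$; we have $(gh)_x=g_{hx}h_x$. The automorphisms form a group $\Aut(T)$. Given $G<\Aut(T)$ and $F\se T$, we write $G_{(F)}$ for the subgroup of elements that fix every point of $F$ with trivial local action, and we abbreviate $G_{(\{x\})}$ to $G_{(x)}$.

Here are the versions of~\cite[6.1]{DM} and~\cite[2.9]{DM} for this setting; see also~\cite{DMW}.

\begin{lem}[Homogeneity]\label{lem:hom}
Let $f\colon F\to F'$ be a type-preserving bijection between subtrees of $T$. Suppose we are given $\gamma_x\in\Gamma_x$ for each $x\in F$ with $c_{fx}(fy)=\gamma_xc_x(y)$ for all distinct $x,y\in F$.

Then $f$ extends to $g\in\Aut(T)$ with $g_x=\gamma_x$ for $x\in F$ and $g_x=1$ for $x\notin F$.
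\end{lem}

\begin{proof}
The point $z$ of (K2) can be chosen in infinitely many ways. Therefore, replacing $c_x$ by $\gamma_xc_x$ for $x\in F$ gives a second kaleidoscopic tree, and we seek an extension of $f$ carrying the second colouring to the first. By a back-and-forth argument, it suffices to show that a bijection $f\colon F\to F'$ between subtrees of two kaleidoscopic trees, preserving types and colours, can be extended to a subtree containing any given $z\notin F$.

Let $W$ be the piece of $F$ containing $z$. If $W=B(x,i)$, then (K1) and (K2) provide a point $z'\in B(fx,i)$ of the type of $z$ with $c_{z'}(fx)=c_z(x)$, and we send $z$ to $z'$. If $W=T(x,y)$ and $z$ is between $x$ and $y$, we send $z$ to a point $z'$ of the same type with $c_{z'}(fx)=c_z(x)$ and $c_{z'}(fy)=c_z(y)$. Otherwise, we add first the median of $x,y,z$ by the second case and then $z$ by the first.
\end{proof}

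\begin{lem}[Patchwork]\label{lem:patch}
Let $(W_\alpha)$ be a family of pairwise disjoint pieces. For each $\alpha$, let $g^\alpha\in\Aut(T)$ preserve $W_\alpha$ and fix its boundary points.

Then the map $g$ that agrees with $g^\alpha$ on each $W_\alpha$ and is the identity elsewhere is an automorphism. Its local action is that of $g^\alpha$ on $W_\alpha$ and is trivial elsewhere.
\end{lem}

\begin{proof}
Let $y\neq z$. If $z$ lies in no $W_\alpha$, then $c_z(gy)=c_z(y)$ by (P1). Suppose that $z\in W_\alpha$. There is nothing to check if $y\in W_\alpha$ as well. If not, let $y^*$ be as in (P2). Applying (P1) to the piece containing $y$, if there is one, we find
$$c_{gz}(gy)=c_{gz}(y)=c_{gz}(y^*)=g^\alpha_z\,c_z(y^*)=g^\alpha_z\,c_z(y).\qedhere$$
\end{proof}

\section{Bounded cohomology from branch points}\label{sec:formula}
Let $T$ be a kaleidoscopic tree and $R\se T$ its set of regular points. A finite set, or a tuple, is \emph{aligned} if it is contained in the arc joining two of its points. An aligned tuple is \emph{monotone} if its entries are distinct and listed in one of the two orders along that arc. Note that an aligned set is a subtree.

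\begin{defn}\label{defn:flexible}
A subgroup $G<\Aut(T)$ is \emph{flexible} if the following hold.
\begin{enumerate}[label=(F\arabic*)]
\item For each $n\geq 0$, the group $G$ is transitive on the monotone tuples in $R^{n+1}$.
\item For each branch type $\tau$, the group $G$ is transitive on the points $x$ of type $\tau$, and the local action maps the stabiliser $G_x$ onto $\Gamma_\tau$.
\item For each subtree $F$, the group $G_{(F)}$ has many commuting conjugates.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:formula}
If $G<\Aut(T)$ is flexible, then for all $n\geq 0$ we have
$$\Hb^{n+2}(G)\ \cong\ \bigoplus_\tau \Hb^n\big(\Gamma_\tau;Z(N_\tau)\big),$$
where $\tau$ ranges over the branch types.
\end{thm}

Let $A^n$ be the space of bounded alternating functions on the aligned tuples in $R^{n+1}$. With the usual coboundary $\delta$, these spaces form a complex of $\Aut(T)$-modules whose cohomology in degree zero is $\RR$. We first determine its cohomology in the other degrees.

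Write $K$ for the kernel of $\delta\colon A^1\to A^2$. Let $\sZ$ be the $\ell^\infty$-product of the spaces $Z(N_b)$ over all branch points $b$; an automorphism $g$ maps the factor at $b$ to the factor at $gb$ by means of $g_b$.

\begin{lem}\label{lem:H1}
There is an exact sequence of $\Aut(T)$-modules $0\to A^0/\RR\to K\to\sZ\to0$.
\end{lem}

\begin{proof}
All pairs are aligned, so that $A^1=\la(R^2)$. By the exactness of~\eqref{eq:full} for the set $R$, the coboundary identifies $K/\delta A^0$ with the space of those $\omega\in Z(R)$ that vanish on aligned triples. We proceed to identify this space with $\sZ$.

Given $(\Omega_b)\in\sZ$, put
$$\omega(x,y,z)=\sum_b\Omega_b\big(c_b(x),c_b(y),c_b(z)\big),$$
where $b$ ranges over the branch points. Each term is an alternating cocycle on $R$. A term can be non-zero only if the triple is not aligned and $b$ is its median. Thus $\omega$ is a bounded cocycle vanishing on aligned triples.

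Conversely, let $\omega$ be such a cocycle and let $x,y,z\in R$ lie in three distinct branches at a point $b$. If $x''$ is a regular point between $b$ and $x$, then $(x'',x,y)$ and $(x'',x,z)$ are aligned, and the cocycle identity gives $\omega(x,y,z)=\omega(x'',y,z)$. For any $x'\in R$ in the same branch at $b$ as $x$, we can choose $x''$ to be between $b$ and $x'$ as well. Hence $\omega(x,y,z)$ depends only on $b$ and on the colours $c_b(x),c_b(y),c_b(z)$. Since every branch contains regular points, this defines an alternating function $\Omega_b$ on $N_b^3$. The cocycle identity for $\Omega_b$ follows from that of $\omega$ for four distinct colours, and it is automatic otherwise. The two constructions are equivariant, isometric and inverse to each other.
\end{proof}

\begin{lem}\label{lem:exact}
The complex $A^\bullet$ is exact in every degree $n\geq2$.
\end{lem}

\begin{proof}
Fix a branch point $o$ and a free ultrafilter on $\NN$. For every branch $B(b,i)$, choose a sequence of regular points such that, for each $z\in B(b,i)$, all but finitely many of its terms are between $b$ and $z$. This is possible by (K2) since $T$ is countable. We use the symbol $p_{b,i}$ as if it were a point: an expression involving such symbols is evaluated on the $k$th terms of the sequences, for $k$ large, and then the limit is taken along the ultrafilter. Cocycle identities persist in this limit.

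Call a finite subset of $R$, or a tuple, \emph{radial} if it is contained in $[o,x]$ for one of its points $x$. It then lies in a single branch at $o$.

Let $f\in A^n$ be a cocycle. Define an element of $A^{n-1}$ by $\sigma\mapsto f(p_{o,i},\sigma)$ when $\sigma$ is radial and lies in $B(o,i)$, and by zero when $\sigma$ is not radial. Its coboundary agrees with $f$ on radial tuples. We can therefore assume that $f$ vanishes on radial tuples.

Consider now an aligned set $S\se R$ that is not radial, with extremities $x,y$. The median $b$ of $o,x,y$ is between $x$ and $y$. Either $b=o$ or there are three distinct branches at $b$; in both cases $b$ is a branch point and hence $b\notin S$. Thus $S=S_i\sqcup S_j$, where $S_i$ and $S_j$ are non-empty radial sets lying in two branches $B(b,i)$ and $B(b,j)$. Having fixed a linear order on each set of colours, we arrange $i<j$ and call $(b,i,j)$ the \emph{data} of $S$. A subset of $S$ is non-radial exactly when it meets both $S_i$ and $S_j$, and then it has the same data.

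Write $p=p_{b,i}$ and $q=p_{b,j}$. Then $S\cup\{p,q\}$ is aligned, whilst $S_i\cup\{p\}$ and $S_j\cup\{q\}$ are radial. For $\rho\in S^{n-1}$, let $h(\rho)=f(p,q,\rho)$ if $\rho$ lies in $S_j$ and $h(\rho)=0$ otherwise. For $\sigma\in S^n$, let
\begin{equation}\label{eq:primitive}
g(\sigma)=f(p,\sigma)-\delta h(\sigma).
\end{equation}
This value depends only on $\sigma$ and on the data, and $\delta g=f$ on $S^{n+1}$.

We claim that $g(\sigma)=0$ when $\sigma$ is radial. If $\sigma$ lies in $S_i$, then $f(p,\sigma)=0$, and $\delta h(\sigma)=0$ because the faces of $\sigma$ are non-empty tuples in $S_i$; here we use $n\geq2$. If $\sigma$ lies in $S_j$, the cocycle identity for $(p,q,\sigma)$ reads
$$f(q,\sigma)-f(p,\sigma)+\delta h(\sigma)=0,$$
and $f(q,\sigma)=0$. This proves the claim.

Define finally $g\in A^{n-1}$ to be zero on radial tuples and to be given on each non-radial tuple by~\eqref{eq:primitive}, using the data of that tuple. Its norm is at most $(n+1)\|f\|$. By the claim, $\delta g=f$ on non-radial tuples, and both sides vanish on radial ones.
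\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
The stabiliser of a monotone tuple in $R^{n+1}$ with underlying set $F$ is $G_{(F)}$ if $n\geq1$, and it contains $G_{(F)}$ with index at most two if $n=0$. It is boundedly acyclic by (F3) and Lemma~\ref{lem:mcc}. By (F1), all aligned tuples of $n+1$ distinct regular points have isomorphic stabilisers. Since $A^n$ is a direct summand of the module of all bounded functions on these tuples, Lemma~\ref{lem:uniform} gives
\begin{equation}\label{eq:Aacyclic}
\Hb^q(G;A^n)=0\qquad(q>0,\ n\geq0).
\end{equation}

By (F1) again, an invariant element of $A^n$ is determined by its common value on the monotone tuples. Reversing a monotone tuple is a permutation of sign $(-1)^{n(n+1)/2}$. Therefore $(A^n)^G$ is one-dimensional if $n\equiv0$ or $3 \pmod 4$ and is zero otherwise. For $n\equiv3\pmod 4$, the coboundary of the cochain with value $1$ has value $\sum_{k=0}^{n+1}(-1)^k=1$. It follows that the complex
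$$0\lra (A^1)^G\lra(A^2)^G\lra(A^3)^G\lra\cdots$$
is exact. Now $0\to K\to A^1\to A^2\to\cdots$ is a resolution by Lemma~\ref{lem:exact}, and we deduce from~\eqref{eq:Aacyclic} that $\Hb^q(G;K)=0$ for all $q\geq0$.

The long exact sequences associated with Lemma~\ref{lem:H1} and with $0\to\RR\to A^0\to A^0/\RR\to0$ now yield
$$\Hb^n(G;\sZ)\ \cong\ \Hb^{n+1}(G;A^0/\RR)\ \cong\ \Hb^{n+2}(G)\qquad(n\geq0).$$

It remains to compute the left hand side. By (F2) and Shapiro's lemma, it is the sum over the branch types $\tau$ of $\Hb^n(G_x;Z(N_\tau))$, where $x$ is a point of type $\tau$. The kernel $G_{(x)}$ of the surjection $G_x\to\Gamma_\tau$ is boundedly acyclic and acts trivially on $Z(N_\tau)$, which is isomorphic to some $\ell^\infty(S)$. Lemma~\ref{lem:uniform} shows that $\Hb^q(G_{(x)};Z(N_\tau))=0$ for $q>0$. We conclude by Lemma~\ref{lem:normal} that $\Hb^n(G_x;Z(N_\tau))\cong\Hb^n(\Gamma_\tau;Z(N_\tau))$.
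\end{proof}

\section{Flexible groups from collars}\label{sec:collars}
The group $\Aut(T)$ satisfies (F1) and (F2) by homogeneity. The obstacle to (F3) is that an automorphism fixing $x$ can move points arbitrarily close to $x$, which leaves no room to displace its support. We create this room by inserting collars. They play the role of the fat points of~\cite{MN}.

\subsection{Inserting collars}
Fix a kaleidoscopic tree $T_0$ and two distinct points $p,q\in T_0$. Put $C=T_0(p,q)$. For any kaleidoscopic tree $T$, let
$$T^+=T\sqcup\{(x,i,z): x\in T,\ i\in N_x,\ z\in C\},$$
where $(x,i,z)$ has the type of $z$. The copy of $C$ indexed by $(x,i)$ is a \emph{collar}; it is inserted at the start of the branch $B(x,i)$, with $p$ on the side of $x$.

Formally, let $\pi\colon T^+\to T$ be the retraction sending $(x,i,z)$ to $x$. For $w\in T^+$, put
$$\rho_{x,i}(w)=\begin{cases} z&\text{if } w=(x,i,z),\\ q&\text{if } \pi w\in B(x,i),\\ p&\text{otherwise.}\end{cases}$$
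The colouring of $T^+$ is defined by
$$c_{(x,i,z)}(w)=c_z(\rho_{x,i}(w)),\qquad c_x(x,i,z)=i,\qquad c_x(w)=c_x(\pi w)\ \text{ if }\pi w\neq x.$$

\begin{lem}\label{lem:plus}
The set $T^+$ is a kaleidoscopic tree. The formula $g(x,i,z)=(gx,g_xi,z)$ embeds $\Aut(T)$ into $\Aut(T^+)$. The local actions are unchanged on $T$ and trivial on the collars.
\end{lem}

\begin{proof}
Take a subtree $F\se T$, finite sets $I_x\se N_x$ containing $c_x(F\setminus\{x\})$ for $x\in F$, and a subtree $E\se C\cup\{p,q\}$ containing $p$, $q$ and a point between them. Note that $p$ and $q$ are leaves of $E$. Attach to each $x\in F$ one copy of $E$ along $p$ for each $i\in I_x$. Replace each edge of $F$ by gluing the two corresponding copies at $q$. Then erase all copies of $q$, which have degree one or two. The resulting simplicial tree shows that
$$F\cup\{(x,i,z): x\in F,\ i\in I_x,\ z\in E\cap C\}$$
is a subtree of $T^+$. Every finite subset of $T^+$ is contained in a set of this form.

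Condition (K1) is inherited from $T$ and $T_0$. Given $w\neq w'$ in $T^+$, there is $(x,i)$ with $\rho_{x,i}(w)\neq\rho_{x,i}(w')$: take a collar containing one of the two points if possible, and take $(w,c_w(w'))$ if not. Applying (K2) in $T_0$ to $\rho_{x,i}(w)$ and $\rho_{x,i}(w')$, we find the required point in this collar.

The statements on automorphisms follow from $\rho_{gx,g_xi}(gw)=\rho_{x,i}(w)$.
\end{proof}

From now on, we set $T_{m+1}=T_m^+$ and $T=\bigcup_m T_m$. This is a kaleidoscopic tree, and we have inclusions
$$\Aut(T_0)<\Aut(T_1)<\cdots<\Aut(T).$$
Composing the maps $\pi$ gives $\Aut(T_m)$-equivariant retractions $\pi_m\colon T\to T_m$. For $x\in T_m$, we call $U_m(x)=\pi_m\inv(x)$ a \emph{star} at $x$. The stars at $x$ decrease with $m$. The following facts are immediate by induction.
\begin{enumerate}[label=(S\arabic*)]
\item The star $U_m(x)$ meets every branch at $x$. It lies in a single branch at any other point of $T_m$.
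\item If $h\in\Aut(T_m)$ fixes $x\in T_m$ with trivial local action, then $h$ is the identity on $U_m(x)$.
\end{enumerate}

\subsection{Locally standard automorphisms}
Let $L$ be the set of $g\in\Aut(T)$ with the following property: for every $x\in T$ there are $m$ with $x\in T_m$ and $h\in\Aut(T_m)$ such that $g=h$ on $U_m(x)$. The same then holds for every larger $m$, and $gU_m(x)=U_m(gx)$. It follows that $L$ is a group. Since it contains every $\Aut(T_m)$, the extension in Lemma~\ref{lem:hom} can always be found in $L$.

\begin{lem}\label{lem:L}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Every $g\in L_{(x)}$ is the identity on some star at $x$.
\item If $g\in L_{(x)}$ and $B$ is a branch at $x$, then the map equal to $g$ on $B$ and to the identity elsewhere belongs to $L$.
\item For every non-trivial $g\in L$ there is a half-tree $D$ with $gD\cap D=\varnothing$. In particular, $L$ acts faithfully on the regular points.
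\end{enumerate}
\end{lem}

\begin{proof}
If $g=h$ on $U_m(x)$, then $g_x=h_x$ by (S1). Thus (i) follows from (S2).

The map in (ii) is an automorphism by Lemma~\ref{lem:patch}. It is the identity on a star at $x$ by (i). On a small star at any other point, it agrees with $g$ or with the identity by (S1).

For (iii), choose $x$ with $gx\neq x$. For $m$ large, $gU_m(x)=U_m(gx)$ is disjoint from $U_m(x)$. It suffices to find a half-tree in $U_m(x)$. Take a branch point $b\in C$ between $p$ and $q$, and a regular point $r\in C$ in a branch at $b$ containing neither $p$ nor $q$. The half-tree rooted at $(x,i,r)\in T_{m+1}$ and not containing $x$ will do, for any $i\in N_x$.
\end{proof}

The next lemma is where the patchwork enters into the cohomology.

\begin{lem}\label{lem:displace}
Let $F$ be a subtree of $T_m$ and let $Y=T\setminus\bigcup_{x\in F}U_m(x)$. There is $u\in\Aut(T_{m+1})_{(F)}$, with trivial local action at all branch points, such that $u^kY\cap Y=\varnothing$ for all $k\geq1$.
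\end{lem}

\begin{proof}
Since $Y$ is the preimage under $\pi_{m+1}$ of $Y'=Y\cap T_{m+1}$, it suffices to displace $Y'$. We work in $T'=T_{m+1}$.

Let $W$ be a piece of $F$ in $T'$. We claim that there is a monotone tuple $(x,x',y',y)$, with $x',y'\in W$ regular, such that $W\cap Y'\se T'(x',y')$ and such that $W$ is either $T'(x,y)$ or the branch at $x$ containing $y$.

If $W=T'(x,y)$ for an edge $xy$ of $F$, pick a regular point $r\in C$ between $p$ and $q$ and take $x'=(x,c_x(y),r)$ and $y'=(y,c_y(x),r)$. If $W=B(x,i)$, we choose all the points in the collar indexed by $(x,i)$, as follows. Take a branch point $b$ between $p$ and $q$ and a point $y$ in a branch at $b$ containing neither $p$ nor $q$. Then take regular points $x'$ between $x$ and $b$, and $y'$ between $b$ and $y$. The set $W\cap Y'$ lies in the branch at $b$ on the side of $q$, and hence in $T'(x',y')$. This proves the claim.

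By homogeneity, there is $u^W\in\Aut(T')$ which fixes $x$ and $y$, maps $x'$ to $y'$, and has trivial local action except possibly at the regular point $x'$. It preserves $W$ and it preserves the order of $[x,y]$. Hence $(u^W)^kx'\in[y',y]$ for all $k\geq1$. It follows that $(u^W)^k$ maps $T'(x',y')$ into the branch at $y'$ containing $y$, which is disjoint from $T'(x',y')$.

We obtain $u$ by patching all the $u^W$ together with Lemma~\ref{lem:patch}.
\end{proof}

For each branch type $\tau$, fix a point $x_\tau\in T_0$ of that type. For every $\gamma\in\Sym(N_\tau)$, choose a bijection $\widehat\gamma$ of $T_0$ which fixes $x_\tau$ and is an automorphism with local action $\gamma$ at $x_\tau$ and trivial elsewhere. It is provided by Lemma~\ref{lem:hom} for the palette of full symmetric groups, and we take $\widehat 1=1$. If $\gamma\in\Gamma_\tau$, then $\widehat\gamma\in\Aut(T_0)<L$.

\begin{prop}\label{prop:flexible}
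There is a countable set $\Sigma\se L$ such that a subgroup $G<L$ is flexible as soon as it contains $\Sigma$ and the elements $\widehat\gamma$ for all $\gamma\in\Gamma_\tau$ and all branch types $\tau$.

Moreover, $T$, $\Sigma$ and the maps $\gamma\mapsto\widehat\gamma$ can be chosen to depend only on the sets of colours and not on the groups of the branch types.
\end{prop}

\begin{proof}
We put three countable families in $\Sigma$. For any two monotone tuples of regular points of the same length, we include an element mapping one to the other. We do the same for any two branch points of the same type. Finally, we include an element $u$ as in Lemma~\ref{lem:displace} for each $m$ and each subtree of $T_m$. By Lemma~\ref{lem:hom}, all these elements can be taken in some $\Aut(T_m)$ with trivial local action at every branch point. This gives the last statement.

Conditions (F1) and (F2) hold for $G$ by construction. Let $H<G_{(F)}$ be finitely generated. By Lemma~\ref{lem:L}(i), there is $m$ with $F\se T_m$ such that $H$ is the identity on $U_m(x)$ for all $x\in F$. The corresponding element $u\in\Sigma$ belongs to $G_{(F)}$. For $k\geq1$ the groups $H$ and $u^kHu^{-k}$ have disjoint supports, whence (F3).
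\end{proof}

\section{Finitely generated simple subgroups}\label{sec:fg}
Proposition~\ref{prop:flexible} allows us to enlarge a group within $L$ without changing its bounded cohomology. We now take advantage of this freedom.

\begin{thm}\label{thm:fg}
The group $L$ is simple. Every countable subset of $L$ is contained in a finitely generated simple subgroup of $L$.
\end{thm}

For a half-tree $B$, denote by $L[B]$ the group of elements of $L$ that are the identity outside $B$. By homogeneity, $L$ is transitive on half-trees, so that all these groups are conjugate. If $B,B'$ are the two half-trees rooted at $x$, then $L_{(x)}=L[B]\times L[B']$ by Lemma~\ref{lem:L}(ii).

\begin{lem}\label{lem:generate}
If $x,y$ are distinct regular points, then $L_{(x)}$ and $L_{(y)}$ generate $L$.
\end{lem}

\begin{proof}
Since $L_{(x)}$ is the stabiliser of a half-tree, it suffices to prove that the group generated is transitive on half-trees.

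Consider the half-trees whose root lies in the branch at $x$ containing $y$. By homogeneity they form two $L_{(x)}$-orbits: the set $I_x$ of those that contain $x$ and the set $O_x$ of those that do not. Define $I_y$ and $O_y$ symmetrically. Every half-tree belongs to one of these four sets. The two half-trees rooted at a point between $x$ and $y$ belong to $I_x\cap O_y$ and to $O_x\cap I_y$. A half-tree rooted in $T(x,y)\setminus[x,y]$ and disjoint from $[x,y]$ belongs to $O_x\cap O_y$. The four sets are therefore contained in one orbit.
\end{proof}

The following double commutator argument goes back to Higman~\cite{Higman}.

\begin{lem}\label{lem:double}
For every non-trivial $g\in L$ there is a half-tree $D$ such that $[[g,a],b]=[a\inv,b]$ for all $a,b\in L[D]$.
\end{lem}

\begin{proof}
Take $D$ as in Lemma~\ref{lem:L}(iii). Then $[g,a]=(gag\inv)a\inv$, and $gag\inv$ commutes with $L[D]$.
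\end{proof}

We next set up the infinite patchwork of~\cite[\S4]{DM}. Fix a monotone tuple $(x,y_0,y_1,y)$ of regular points of $T_0$. Let $B$ be the half-tree of $T$ rooted at $x$ that contains $y$, and let $B'$ be the other one. By Lemmas~\ref{lem:hom} and~\ref{lem:patch}, there is $t\in\Aut(T_0)$ which fixes $y$, maps $y_0$ to $y_1$, and fixes every point of $T_0\setminus B$ with trivial local action. By (S2) we have $t\in L[B]$.

Choose a half-tree $A$ with root $r\in T_0$ such that $A\cup\{r\}\se T(y_0,y_1)$; it can be found in a third branch at any branch point of $T_0$ between $y_0$ and $y_1$. The points $t^ky_0$ increase along $[x,y]$, and hence the sets $t^k(A\cup\{r\})$, $k\in\ZZ$, are pairwise disjoint.

\begin{lem}\label{lem:infinite}
For any family $(a_k)_{k\in\ZZ}$ in $L[A]$, the patchwork $\prod_k t^ka_kt^{-k}$ belongs to $L[B]$.

Every element of $L[A]$ is a commutator of two elements of $L[B]$.
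\end{lem}

\begin{proof}
The patchwork is an automorphism by Lemma~\ref{lem:patch}. By (S1), a star $U_0(z)$ meets $t^kA$ only if $z\in t^k(A\cup\{r\})$, and thus for at most one $k$. On each such star, the patchwork agrees therefore with an element of $L$. Since these stars cover $T$, it belongs to $L$.

Given $a\in L[A]$, put $h=\prod_{k\geq0}t^kat^{-k}$. Then $a=[h,t]$, which is Tits's identity.
\end{proof}

In particular, the group attached to a half-tree is never abelian.

\begin{proof}[Proof of Theorem~\ref{thm:fg}]
By Lemma~\ref{lem:double}, a non-trivial normal subgroup of $L$ contains the derived subgroup of $L[D]$ for some half-tree $D$, and hence for all of them. By Lemma~\ref{lem:infinite} it contains $L[A]$, and hence every $L[D]$. Thus $L$ is simple by Lemma~\ref{lem:generate}.

There is an involution $f\in L$ exchanging $B$ and $B'$. Indeed, take any $f_0\in L$ exchanging them, and let $f$ be $f_0$ on $B$ and $f_0\inv$ on $B'$. This is the product of $f_0$ with the restriction of $f_0^{-2}$ to $B'$, which is in $L$ by Lemma~\ref{lem:L}(ii). Let $\Phi\se L$ be a finite set containing $t$, $f$ and, for each of the four half-trees rooted at $x$ or $y$, an element mapping it onto $A$.

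Any countable subset of a simple group lies in a countable simple subgroup: adjoin repeatedly the conjugators needed to express each element in the normal closure of each non-trivial element. Let thus $\Delta<L$ be a countable simple subgroup containing the given countable set, the set $\Phi$, and two non-commuting elements of $L[D]$ for each half-tree $D$.

By Lemma~\ref{lem:generate}, every element of $L$ is a product of $\langle\Phi\rangle$-conjugates of elements of $L[A]$. By Lemma~\ref{lem:infinite}, each of the latter is a $\langle\Phi\rangle$-conjugate of a commutator of two elements of $L[A]$. Hence there is a sequence $(a_n)_{n\geq0}$ in $L[A]$ such that $\Delta$ is contained in the group generated by $\Phi$ and the commutators $[a_m,a_n]$. Following Neumann--Neumann~\cite{NN}, we store this sequence at sparse positions:
$$s_0=\prod_{n\geq0}t^{2^n}a_nt^{-2^n}\in L[B],\qquad s=s_0\cdot fs_0\inv f\inv.$$

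For $m\neq n$, the sets $\{2^k-2^m:k\geq0\}$ and $\{2^k-2^n:k\geq0\}$ meet only in $0$. Moreover, all conjugates of $s$ by powers of $t$ have the same restriction to $B'$. It follows that
$$\big[t^{-2^m}st^{2^m},\ t^{-2^n}st^{2^n}\big]=[a_m,a_n].$$
Therefore the finitely generated group $H=\langle\Phi,s\rangle$ contains $\Delta$.

Let $G$ be the normal closure of $\Delta$ in $H$. The quotient $H/G$ is generated by the image of $s$. Since $fsf\inv=s\inv$ and $f\in G$, it has order at most two. Thus $G$ is finitely generated.

Finally, let $M\lhd G$ be non-trivial and let $\Delta'$ be any $H$-conjugate of $\Delta$. Then $\Delta'<G$, and $\Delta'$ contains two non-commuting elements of $L[D]$ for every half-tree $D$. Lemma~\ref{lem:double} shows that $M\cap\Delta'$ is non-trivial, so that $\Delta'<M$ by the simplicity of $\Delta'$. These conjugates generate $G$, and we conclude that $M=G$.
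\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:i:local}]
Take the palette whose branch types are given by the pairs $(N_i,\Gamma_i)$. By Theorem~\ref{thm:fg}, there is a finitely generated simple group $G<L$ containing the countably many elements listed in Proposition~\ref{prop:flexible}. It is flexible and Theorem~\ref{thm:formula} applies.
\end{proof}

\section{Shifting the degree}\label{sec:shift}
It remains to find local groups that contribute in a prescribed degree. Let $\Lambda$ be a group of permutations of an infinite countable set $X$ with a base point $x_0$. Denote by $\Symf(\NN)$ the group of finitely supported permutations of $\NN=\{0,1,\ldots\}$ and put
$$\Lambda^\sharp=\Big(\bigoplus_{k\in\NN}\Lambda\Big)\rtimes\Symf(\NN).$$
A \emph{line} is a sequence $\ell=(\ell_k)_{k\in\NN}$ in $X\sqcup\{*\}$ with exactly one entry equal to $*$ and all but finitely many entries equal to $x_0$. The position of $*$ is the \emph{direction} of the line. Letting $\Lambda$ fix $*$, we obtain a faithful action of $\Lambda^\sharp$ on the infinite countable set $\sL(X)$ of lines.

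\begin{prop}\label{prop:shift}
Let $\Lambda<\Aut(T)$ be a flexible group acting faithfully on the set $X$ of regular points of a kaleidoscopic tree $T$. Then for all $n\geq0$ we have
$$\Hb^n\big(\Lambda^\sharp;Z(\sL(X))\big)\ \cong\ \Hb^{n+1}(\Lambda).$$
\end{prop}

\begin{proof}
Write $\Gamma=\Lambda^\sharp$ and $\sL=\sL(X)$. By (F1), the group $\Lambda$ is doubly transitive on $X$.

Call a group \emph{negligible} if it has a normal subgroup with locally finite quotient which is a restricted direct sum of pointwise stabilisers in $\Lambda$ of one or two points of $X$. Each such stabiliser contains a group $\Lambda_{(F)}$ with index at most two. By (F3), Lemma~\ref{lem:mcc} and two applications of Lemma~\ref{lem:normal}, negligible groups are boundedly acyclic. A restricted direct sum of negligible groups is negligible, and it has each summand as a retract. Therefore Lemma~\ref{lem:uniform} applies to every action with negligible stabilisers.

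We claim that
\begin{equation}\label{eq:pairs}
\Hb^q\big(\Gamma;\la(\sL^2)\big)=0\qquad\text{for all }q\geq0.
\end{equation}
Split $\la(\sL^2)=E_1\oplus E_2$, where $E_1$ is supported on the pairs of lines with different directions and $E_2$ on the pairs with the same direction.

Let $\ell,\ell'$ have directions $i\neq j$. For every $k$, the set $\{\ell_k,\ell'_k\}\setminus\{*\}$ consists of one or two points of $X$. The stabiliser of $(\ell,\ell')$ meets $\bigoplus\Lambda$ in the sum of the pointwise stabilisers of these sets, and the quotient embeds in $\Symf(\NN)$. It is thus negligible, and hence $\Hb^q(\Gamma;E_1)=0$ for $q>0$. Moreover, some element of $\Gamma$ exchanges $\ell$ and $\ell'$. Indeed, apply first the transposition of $i$ and $j$. Then correct the coordinates $i$ and $j$ by transitivity, and exchange $\ell_k$ with $\ell'_k$ by double transitivity for the finitely many other $k$ where they differ. Thus $E_1$ has no non-zero invariant vector.

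The module $E_2$ is an $\ell^\infty$-product over the directions, which are permuted transitively. The stabiliser of the direction $0$ is $\Lambda\times\Gamma'$, where $\Gamma'$ is defined like $\Gamma$ using the indices $k\geq1$. The corresponding factor is $\la(P^2)$, where $P$ is the set of sequences $(x_k)_{k\geq1}$ in $X$ that are eventually equal to $x_0$. As above, the stabilisers of $\Gamma'$ on $P^2$ are negligible and any two elements of $P$ can be exchanged. Hence $\Hb^q(\Gamma';\la(P^2))=0$ for all $q\geq0$. Lemma~\ref{lem:normal} for the normal subgroup $\Gamma'$ and Shapiro's lemma give $\Hb^q(\Gamma;E_2)=0$ for all $q\geq 0$. This proves~\eqref{eq:pairs}.

Next, $\Gamma$ has many commuting conjugates. Indeed, a finitely generated subgroup involves only a finite block of indices, and we can permute cyclically any number of disjoint blocks of that size. Thus $\Gamma$ is boundedly acyclic. Using this and~\eqref{eq:pairs}, the exact sequence
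$$0\lra\RR\lra\ell^\infty(\sL)\lra\la(\sL^2)\lra Z(\sL)\lra0$$
yields, for all $n\geq0$,
$$\Hb^n(\Gamma;Z(\sL))\ \cong\ \Hb^{n+1}(\Gamma;\ell^\infty(\sL)/\RR)\ \cong\ \Hb^{n+1}(\Gamma;\ell^\infty(\sL)).$$
Finally, $\Gamma$ is transitive on $\sL$, and the stabiliser of the line $(*,x_0,x_0,\ldots)$ is the direct product of $\Lambda$ with a negligible group. By Shapiro's lemma and Lemma~\ref{l:dummy@} the last space is $\Hb^{n+1}(\Lambda)$.
\end{proof}

A finitely supported sequence $(d_n)$ can now be realised by induction on its length. For a general sequence there is no first step, and we construct all the levels simultaneously.

\begin{proof}[Proof of Theorem~\ref{thm:i:main}]
For each $k\geq2$, consider the following types. There is the regular type, and a branch type $\lambda$ with colour set $\NN$. If $d_k$ is finite, there are $d_k$ further branch types with three colours each; if $d_k=2^{\aleph_0}$, there is one further branch type with infinitely many colours. These further types are given the trivial group. The group of type $\lambda$ will be specified below.

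Let $T^k$, $\Sigma^k$ and $\gamma\mapsto\widehat\gamma$ be as in Proposition~\ref{prop:flexible} for these colour sets; we recall that they do not depend on the group of type $\lambda$. Let $X^k$ be the set of regular points of $T^k$, with some base point. For each $k$, identify the colours of type $\lambda$ in $T^k$ with $\sL(X^{k+1})$ by an arbitrary bijection.

We define countable groups $\Lambda_{k,m}$ acting on $T^k$ by induction on $m$, for all $k$ at once:
$$\Lambda_{k,0}=\langle\Sigma^k\rangle,\qquad \Lambda_{k,m+1}=\big\langle\Sigma^k,\ \widehat\gamma\ :\ \gamma\in\Lambda_{k+1,m}^\sharp\big\rangle.$$
This makes sense because $\Lambda_{k+1,m}$ is a group of permutations of $X^{k+1}$, by Lemma~\ref{lem:L}(iii) applied to the palette of full symmetric groups. The groups increase with $m$, and their unions $\Lambda_k=\bigcup_m\Lambda_{k,m}$ are countable and satisfy
$$\Lambda_k=\big\langle\Sigma^k,\ \widehat\gamma\ :\ \gamma\in\Lambda_{k+1}^\sharp\big\rangle.$$
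We now give the type $\lambda$ of $T^k$ the group $\Lambda_{k+1}^\sharp$. By Proposition~\ref{prop:flexible}, every $\Lambda_k$ is flexible for the resulting palette.

In the formula of Theorem~\ref{thm:formula} for $\Lambda_k$, the types with trivial group contribute only to degree two, with total dimension $d_k$. By Proposition~\ref{prop:shift}, the type $\lambda$ contributes $\Hb^{n+1}(\Lambda_{k+1})$ to degree $n+2$, and this vanishes for $n=0$. Therefore
$$\dim\Hb^2(\Lambda_k)=d_k\qquad\text{and}\qquad\Hb^{n+1}(\Lambda_k)\cong\Hb^n(\Lambda_{k+1})\quad(n\geq2).$$
It follows that $\Hb^n(\Lambda_2)\cong\Hb^2(\Lambda_n)$ has dimension $d_n$ for every $n\geq2$. Theorem~\ref{thm:i:local}, applied to the palette of $T^2$, provides a finitely generated simple group with the same bounded cohomology as $\Lambda_2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM}
M.~Bucher and N.~Monod, \emph{The bounded cohomology of $\mathrm{SL}_2$ over local fields and $S$-arithmetic groups}, Int. Math. Res. Not. IMRN (2019), 1601--1611.

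\bibitem{CFLM}
C.~Campagnolo, F.~Fournier-Facio, Y.~Lodha and M.~Moraschini, \emph{An algebraic criterion for the vanishing of bounded cohomology}, arXiv:2311.16259.

\bibitem{DM}
B.~Duchesne and N.~Monod, \emph{Structural properties of dendrite groups}, Trans. Amer. Math. Soc. \textbf{371} (2019), 1925--1949.

\bibitem{DMW}
B.~Duchesne, N.~Monod and P.~Wesolek, \emph{Kaleidoscopic groups: permutation groups constructed from dendrite homeomorphisms}, Fund. Math. \textbf{247} (2019), 229--274.

\bibitem{FLM1}
F.~Fournier-Facio, C.~L\"oh and M.~Moraschini, \emph{Bounded cohomology and binate groups}, J. Aust. Math. Soc. \textbf{115} (2023), 204--239.

\bibitem{FLM2}
F.~Fournier-Facio, C.~L\"oh and M.~Moraschini, \emph{Bounded cohomology of finitely generated groups: vanishing, non-vanishing, and computability}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{25} (2024).

\bibitem{Frigerio}
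R.~Frigerio, \emph{Bounded cohomology of discrete groups}, Math. Surveys Monogr. 227, Amer. Math. Soc., 2017.

\bibitem{Higman}
G.~Higman, \emph{On infinite simple permutation groups}, Publ. Math. Debrecen \textbf{3} (1954), 221--226.

\bibitem{Johnson}
B.~E.~Johnson, \emph{Cohomology in Banach algebras}, Mem. Amer. Math. Soc. 127, 1972.

\bibitem{Loeh}
C.~L\"oh, \emph{A note on bounded-cohomological dimension of discrete groups}, J. Math. Soc. Japan \textbf{69} (2017), 715--734.

\bibitem{MM}
S.~Matsumoto and S.~Morita, \emph{Bounded cohomology of certain groups of homeomorphisms}, Proc. Amer. Math. Soc. \textbf{94} (1985), 539--544.

\bibitem{Monod01}
N.~Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer, 2001.

\bibitem{Monod22}
N.~Monod, \emph{Lamplighters and the bounded cohomology of Thompson's group}, Geom. Funct. Anal. \textbf{32} (2022), 662--675.

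\bibitem{MN}
N.~Monod and S.~Nariman, \emph{Bounded and unbounded cohomology of homeomorphism and diffeomorphism groups}, Invent. Math. \textbf{232} (2023), 1439--1475.

\bibitem{MR}
M.~Moraschini and G.~Raptis, \emph{Amenability and acyclicity in bounded cohomology}, Rev. Mat. Iberoam. \textbf{39} (2023), 2371--2404.

\bibitem{NN}
B.~H.~Neumann and H.~Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{34} (1959), 465--479.

\bibitem{Tits}
J.~Tits, \emph{Sur le groupe des automorphismes d'un arbre}, in: Essays on topology and related topics, Springer, 1970, 188--211.

\end{thebibliography}

\medskip
\noindent\emph{Correction.} The reference in the last sentence of the proof of Proposition~\ref{prop:shift} is to Lemma~\ref{lem:normal}.
\end{document}
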